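\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\vol{\mathrm{vol}}
\newcommand\Isom{\mathrm{Isom}}
\newcommand\dist{\mathrm{dist}}
\newcommand\hg{\hat g}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{center}
{\Large Rigidity of almost isometric group actions\\[1mm] on a compact Riemannian manifold\\[5mm]}
{Claude. Autonomous unpublished manuscript}\\[5mm]
\begin{minipage}[c]{0.85\textwidth}\small
\begin{center}{\bf Abstract}\end{center}
Let a group with Kazhdan's property (T) act on a closed Riemannian manifold $M$, and suppose that the generators are $(1+\eps)$-bi-Lipschitz. We show that for small $\eps$ the action is conjugate to an action by isometries of $M$. The conjugacy is $C\eps$-close to the identity and bi-H\"older with exponent $1-C\eps$.

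In particular, isometric actions of Kazhdan groups are topologically rigid under $C^1$ perturbations. This is the endpoint missing from the theorem of Fisher--Margulis [Invent. Math. {\bf 162} (2005), 19--80], which treats $C^k$ perturbations with $k>1$. The result also applies to every group all of whose elements are $(1+\eps)$-bi-Lipschitz, and such groups are smoothable as soon as $\eps$ is small in terms of the dimension alone.

The proof combines the rigidity estimates of Friesecke--James--M\"uller and Conti--Dolzmann--M\"uller with a harmonic approximation argument, carried out at every scale for an invariant operator with unbounded coefficients.
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Main result}

Smooth perturbations of an isometric action of a Kazhdan group arise only from changes of coordinates.

\begin{theorem}[\cite{FM}, Theorem 1.1]\label{th:FM}
Let $\Gamma$ be a discrete group with property (T) and let $\rho_0$ be an action of $\Gamma$ by isometries of a closed Riemannian manifold. Let $k>1$ and $0<k'<k$. Then every action which is sufficiently close to $\rho_0$ in $C^k$, on a finite generating set, is conjugate to $\rho_0$ by a map of class $C^{k'}$ close to the identity.
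\end{theorem}

This theorem builds on work of Zimmer \cite{Zi84,Zi87} on invariant metrics, and of Benveniste \cite{Be} on cocompact lattices of higher rank. Its proof constructs an intertwining map in a Sobolev space which embeds into $C^1$. Being $C^1$ close to the identity, that map is invertible. For $k=1$ one has only the spaces $W^{1,p}$, and a map which is $W^{1,p}$ close to the identity need not be injective. To our knowledge the case $k=1$ has remained open. Brown, Damjanovi\'c and Zhang \cite{BDZ} used $W^{1,p}$ bounds to show that certain $C^1$ actions of lattices are precompact in a H\"older topology, and hence finite in low dimensions. This does not provide a conjugacy.

For compact groups, $C^1$ close actions are conjugate by results of Palais \cite{Pa61} and Grove--Karcher \cite{GK}. The Lipschitz case is delicate even for finite groups. Grillet \cite{Gr} showed that actions of finite cyclic groups on closed $3$-manifolds by $(1+\frac1{4000})$-bi-Lipschitz maps are conjugate to smooth actions. We know of no such result in higher dimensions.

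For a single map, the relation between metric distortion and distance to isometries is well understood. The optimal $L^p$ estimate in Euclidean space is due to Friesecke, James and M\"uller \cite{FJM}. On manifolds, Kupferman, Maor and Shachar \cite{KMS} proved compactness, and Conti, Dolzmann and M\"uller \cite{CDM} proved the linear estimate for self-maps; see also \cite{CDM26} for smooth approximations. We use these estimates, and the method behind them, to straighten a whole group at once.

We call $(S,\kappa)$, with $S\subset\Gamma$ and $\kappa>0$, a \emph{Kazhdan pair} for a countable group $\Gamma$ if, for every unitary representation $\pi$ and every vector $\xi$,
\begin{equation}\label{eq:kazhdan}
\|\xi-P\xi\|\le\kappa^{-1}\sup_{s\in S}\|\pi(s)\xi-\xi\|.
\end{equation}
Here $P$ is the orthogonal projection onto the invariant vectors. We do not require $S$ to be finite.

\begin{theorem}\label{th:main}
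Let $M$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge2$ and let $\kappa>0$. There exist $\eps_0>0$ and $C>0$, depending only on $M$ and $\kappa$, with the following property. Let $\Gamma$ be a countable group with Kazhdan pair $(S,\kappa)$ which acts on $M$ by homeomorphisms. Assume that each $s\in S$ acts as a $(1+\eps)$-bi-Lipschitz map, where $0<\eps\le\eps_0$. Then there exist a homomorphism $\rho:\Gamma\to\Isom(M)$ and a homeomorphism $\phi:M\to M$ such that
$$\phi\circ\gamma=\rho(\gamma)\circ\phi\qquad\text{for all }\gamma\in\Gamma.$$
Moreover, for all $x,x'\in M$,
\begin{gather}
d(\phi(x),x)\le C\eps,\label{eq:close}\\
C^{-1}d(x,x')^{1+C\eps}\le d(\phi(x),\phi(x'))\le C\,d(x,x')^{1-C\eps}.\label{eq:holder}
\end{gather}
\end{theorem}

If one does not insist on the given metric, the threshold is independent of the manifold.

\begin{theorem}\label{th:smooth}
For $n\ge2$ and $\kappa>0$ there exists $\eps_1=\eps_1(n,\kappa)>0$ with the following property. Let $M$ and $\Gamma$ be as in Theorem~\ref{th:main}, but with $\eps\le\eps_1$. Then the topological manifold $M$ carries a smooth structure and a smooth Riemannian metric for which $\Gamma$ acts by isometries.
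\end{theorem}

Two kinds of Kazhdan pairs are of interest. A group with property (T) has one with $S$ finite \cite{BHV}. This gives the case $k=1$ of Theorem~\ref{th:FM}.

\begin{corollary}\label{co:C1}
Let $\Gamma$ be a discrete group with property (T) and finite generating set $S$, let $M$ be as above, and let $\rho_0:\Gamma\to\Isom(M)$ be a homomorphism. There exist $\eps_0,C>0$ with the following property. Suppose that $\Gamma$ acts on $M$ and that, for some $0<\eps\le\eps_0$, each $s\in S$ acts as a $(1+\eps)$-bi-Lipschitz map with $\sup_x d(sx,\rho_0(s)x)\le\eps$. Then the action is conjugate to $\rho_0$ by a homeomorphism which satisfies \eqref{eq:close} and \eqref{eq:holder}. This applies in particular to all sufficiently small $C^1$ perturbations of $\rho_0$.
\end{corollary}

On the other hand, $(\Gamma,1)$ is a Kazhdan pair for every $\Gamma$, because $P\xi$ lies in the closed convex hull of the orbit of $\xi$.

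\begin{corollary}\label{co:uniform}
Let $M$ be as above and consider any group of $(1+\eps)$-bi-Lipschitz homeomorphisms of $M$. If $\eps\le\eps_0(M)$, it is topologically conjugate to a subgroup of $\Isom(M)$. If $\eps\le\eps_1(n)$, it acts by isometries for some smooth structure and some smooth metric.
\end{corollary}

The second assertion extends the result of \cite{Gr} to all groups and all dimensions, though we do not compute $\eps_1$. For $n\ge4$ we do not claim that the new smooth structure is diffeomorphic to the old one. Neither hypothesis of Theorem~\ref{th:main} can be dropped, as is shown by a north--south diffeomorphism of the sphere close to the identity, and by the linear action of $SL(3,\mathbb Z)$ on the torus.

\subsection{Strategy of proof}

The idea in \cite{FJM,CDM} is that a map with small metric deficit is almost harmonic. It can therefore be replaced by the solution of an elliptic or parabolic equation, with an error which is linear in the deficit. That solution is regular enough to be compared with an isometry. For group actions, solving an equation has a second advantage: if the equation is invariant and uniquely solvable, then the solution is equivariant. We proceed in four steps.

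\begin{enumerate}
\item Invariant metric: \quad Following Zimmer \cite{Zi84}, we obtain from \eqref{eq:kazhdan} an invariant measurable metric $\hg$ and an invariant measure $m$. Their deviation from $g$ and $\vol$ may be unbounded, but it has size $\eps$ in an exponential norm. By the estimate of \cite{CDM}, the whole group is then $C\eps$-close to isometries.

\item Almost Euclidean charts: \quad On a given small ball, $\hg$ may be far from $g$. We show that every orbit contains, at every scale, the centre of a ball on which $\hg$ is $L^q$ close to $g$. Moving these balls back by the action, we get almost Euclidean charts at all points and all scales. By the estimate of \cite{FJM}, the transition maps are $C\eps$-close to similarities.

\item Almost harmonicity: \quad In each chart, a solution of the Poisson equation for $(\hg,m)$ is harmonic up to an error of order $\eps$. Hence a solution which is almost affine and nonconstant at one scale stays so at all smaller scales. It follows that $n$ independent solutions of this kind separate points.

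\item Conclusion: \quad We solve an equivariant Poisson equation whose solution is close to an embedding of $M$, and project the solution back to $M$. The resulting map intertwines the action with an isometric one, and it is injective by the previous step.
\end{enumerate}

Several ingredients are borrowed. The use of an equivariant embedding followed by a projection is taken from \cite{FM}. The third step is a version of the transformation argument in the canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite{CJN}. Charts controlled only in $W^{1,p}$ appear in work of Lee, Naber and Neumayer \cite{LNN}. In the proof of Theorem~\ref{th:smooth} we expand solutions in harmonic coordinates, as Avellaneda and Lin \cite{AL} do in homogenization. The main new point is the second step, which makes such arguments available without any uniform Lipschitz bound on the group.

\section{Preliminaries and notation}

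We write $g$, $d$ and $\vol$ for the metric, distance and volume of $M$, and $B(z,r)$ for balls in $M$. By $B_r$ we denote the ball of radius $r$ about $0$ in $\R^n$.

Our hypotheses do not change if $g$ is multiplied by a constant. Taking this constant large, we may assume that the injectivity radius exceeds $1$, that $|g_{ij}(y)-\delta_{ij}|\le|y|^2/(2n)$ for $|y|\le1$ in all normal coordinates, and that
\begin{equation}\label{eq:weight}
\int_M\psi_r(d(z,x))\,d\vol(x)\le C_nr^n\quad\text{for $z\in M$, $r\le1$,}
\end{equation}
where $\psi_r(t):=(1+t/r)^{-n-1}$. Indeed, $r^{-n}$ times this integral converges to its Euclidean value as $r\to0$, uniformly in $z$.

\subsection{Kazhdan pairs and concentration}

Applying \eqref{eq:kazhdan} to $\ell^2(\Gamma/\langle S\rangle)$ shows that $S$ generates $\Gamma$. Thus in Theorem~\ref{th:main} all elements of $\Gamma$ act as bi-Lipschitz maps. The next lemma is a form of the Gromov--Milman principle \cite{GM} that a spectral gap implies exponential concentration.

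\begin{lemma}\label{le:concentration}
Let $\Gamma$ act on a finite measure space, preserving the measure $\mu$. Let $F$ be a real measurable function with $|F\circ s-F|\le\tau$ almost everywhere for each $s\in S$. Assume that $\mu(E\cap\{F\le0\})\ge\frac12\mu(E)$ for all invariant sets $E$. Then, with $c_0:=2\log(1+\kappa/4)$,
$$\int_Ee^{c_0F/\tau}\,d\mu\le8\mu(E)\qquad\text{for all invariant sets }E.$$
\end{lemma}

\begin{proof}
Let $f:=1_E\exp(c_0\min(F,N)/(2\tau))$. Then $|f\circ s-f|\le\frac\kappa4f$, so that $\|f-Pf\|\le\frac14\|f\|$ in $L^2(\mu)$. Here $P$ is the conditional expectation onto invariant sets. For $A:=\{F\le0\}$ we have $P1_A\ge\frac12$, and hence
$$\|Pf\|^2\le2\int_A(Pf)^2\,d\mu\le4\mu(E)+4\|f-Pf\|^2.$$
It follows that $\|f\|^2\le4\mu(E)+\frac5{16}\|f\|^2$. Now let $N\to\infty$.
\end{proof}

\subsection{Geometric rigidity}

We use the following results, all with $p=2n$.

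\begin{theorem}\label{th:rigidity}
Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] {\rm(\cite{FJM}, and \cite{CDM14} for $p\ne2$.)} For $f\in W^{1,p}(B_1;\R^n)$ there is $R\in SO(n)$ with $\|\nabla f-R\|_{L^p}\le C\|\dist(\nabla f,SO(n))\|_{L^p}$.
\item[(ii)] {\rm(\cite{CDM}.)} Let $M$ be oriented and isometrically embedded in a Euclidean space. For $f\in W^{1,p}(M;M)$ there is an orientation preserving isometry $R$ with $\|f-R\|_{W^{1,p}}\le C\|\dist(df,SO(M))\|_{L^p}$.
\item[(iii)] {\rm(\cite{KMS}.)} Let $M$ and $N$ be closed, oriented and of equal dimension. If the infimum of $\|\dist(df,SO(M,N))\|_{L^p}$ over $W^{1,p}(M;N)$ is zero, then there is a smooth orientation preserving local isometry $M\to N$.
\end{enumerate}
\end{theorem}

Here $SO(M,N)$ stands for the orientation preserving linear isometries between the relevant tangent spaces, and $SO(M)=SO(M,M)$. We write $O(M)$ if no orientation is prescribed.

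\begin{lemma}\label{le:global}
For every bi-Lipschitz homeomorphism $f$ of $M$ there is $R\in\Isom(M)$ with
$$\sup_xd(f(x),Rx)\le C_M\,e,\qquad e:=\|\dist(df,O(M))\|_{L^{2n}}.$$
\end{lemma}

\begin{proof}
We may assume that $e$ is small. Let first $M$ be oriented. Then $\det df$ has constant sign. If it is positive, the claim follows from Theorem~\ref{th:rigidity}(ii) and Morrey's inequality. If it is negative and $M$ has an orientation reversing isometry, we compose with it. If there is no such isometry, then $e$ is bounded from below by Theorem~\ref{th:rigidity}(iii), since a local isometry of $M$ to itself is a covering of degree one.

If $M$ is not orientable, lift $f$ to an orientation preserving map of the oriented double cover. The lift commutes with the deck involution $j$. If $\tilde R$ is an isometry at distance $O(e)$ from the lift, so is $j\tilde Rj$. The midpoint of $\tilde R$ and $j\tilde Rj$, for a bi-invariant metric on the isometry group, commutes with $j$ and descends to $M$.
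\end{proof}

\subsection{Almost homomorphisms}

The following averaging argument goes back to Grove, Karcher and Ruh \cite{GKR} and to Kazhdan \cite{Ka}. All integrals over compact groups refer to the Haar probability measure.

\begin{lemma}\label{le:hom}
Let $G\subset O(N)$ be a closed subgroup, $H$ a compact metrizable group, and $R:H\to G$ a Borel map. Set $\delta:=\sup_{h,k}|R(hk)-R(h)R(k)|$. If $\delta\le\delta_G$, then there is a Borel homomorphism $\rho:H\to G$ with $\sup|\rho-R|\le C_G\delta$.
\end{lemma}

\begin{proof}
Let $A(h,k):=R(hk)R(k)^{-1}$ and $\bar A(h):=\int_HA(h,k)\,dk$. We have $|A(h,k)-R(h)|\le\delta$ and $A(hh',k)=A(h,h'k)A(h',k)$. Therefore
$$\bar A(hh')-\bar A(h)\bar A(h')=\int_H\big(A(h,h'k)-\bar A(h)\big)\big(A(h',k)-\bar A(h')\big)\,dk=O(\delta^2).$$
Since $G$ is a compact submanifold, $\dist(\bar A(h),G)=O(\delta^2)$. Projecting $\bar A$ to $G$ gives a Borel map with defect $O(\delta^2)$ at distance $O(\delta)$ from $R$. The iterates of this construction converge uniformly to a homomorphism.
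\end{proof}

\section{An invariant metric and almost Euclidean charts}\label{se:metric}

From now on $\Gamma$ acts as in Theorem~\ref{th:main}, and $\eps$ is small in terms of $n$ and $\kappa$. In Sections~\ref{se:metric}--\ref{se:iteration} the constants $c$ and $C$ depend only on $n$ and $\kappa$, unless a subscript indicates a further dependence.

\subsection{The invariant metric}

Let $\mathcal P_x$ be the space of scalar products on $T_xM$, with the distance $\dist(q,q'):=|\log(q^{-1}q')|$. It is a simply connected symmetric space of nonpositive curvature and dimension at least three. Linear isomorphisms of tangent spaces induce isometries between these spaces.

\begin{proposition}\label{pr:metric}
There exist a $\Gamma$-invariant measurable Riemannian metric $\hg$ and a $\Gamma$-invariant measure $m=w\,\vol$, with $w>0$ and $m(M)\le\vol(M)$, such that
$$D(x):=\dist(\hg_x,g_x)+|\log w(x)|$$
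satisfies
\begin{equation}\label{eq:exp}
\int_Ee^{c_1D/\eps}\,dm\le C\,m(E)\qquad\text{for every invariant set }E\subset M.
\end{equation}
Here $c_1>0$ depends only on $n$ and $\kappa$.
\end{proposition}

\begin{proof}
{\it Step 1}: The measure.
We equip $\mathcal P:=\bigcup_x\mathcal P_x$ with the product of $\vol$ and the Riemannian measure of the fibres. With $J_\gamma:=|\det d\gamma|$, the formula
$$(\pi(\gamma^{-1})\xi)(x,q):=J_\gamma(x)^{1/2}\,\xi(\gamma x,d\gamma(x)_*q)$$
defines a unitary representation on $L^2(\mathcal P)$. We write $\xi_x:=\xi(x,\cdot)$. Choose $\xi_x(q):=\chi(\dist(q,g_x))$, where $\chi$ is Lipschitz, has compact support, and is normalized so that $\|\xi_x\|=1$.

For $s\in S$ we have $\dist(s^*g,g)+|J_s-1|\le C\eps$. Thus $\|(\pi(s)\xi-\xi)_x\|\le C\eps$ for almost every $x$. Let $\eta:=P\xi$. If $E$ is invariant, multiplication by $1_E$ commutes with $\pi$ and $P$, and \eqref{eq:kazhdan} gives
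\begin{equation}\label{eq:eta}
\int_E\|\eta_x-\xi_x\|^2\,d\vol\le C\eps^2\vol(E).
\end{equation}
Set $w(x):=\|\eta_x\|^2$. Then $m:=w\,\vol$ is invariant, and $m(E)\le\vol(E)$ for invariant $E$. The set $\{w=0\}$ is invariant, so it is a null set by \eqref{eq:eta}.

\medskip
{\it Step 2}: The metric.
Let $\nu_x$ and $\nu_x^0$ be the probability measures on $\mathcal P_x$ with densities $|\eta_x|^2/w(x)$ and $\xi_x^2$. The function
$$\Phi_x(q):=\int\big(\dist(q,q')-\dist(g_x,q')\big)\,d\nu_x(q')$$
is coercive. It is strictly convex, because geodesics are $\nu_x$-null. Let $\hg_x$ be its minimizer. Replacing the base point $g_x$ changes $\Phi_x$ only by a constant, and the family $\nu_x$ is equivariant. Hence $\hg$ is invariant.

Define $\Phi_x^0$ in the same way from $\nu_x^0$. The inverse of the exponential map at $g_x$ is $1$-Lipschitz and preserves distances to $g_x$. It maps $\nu^0_x$ to a fixed even, absolutely continuous measure with compact support. Comparison with the corresponding Euclidean function gives $\Phi_x^0(q)\ge c\min(t^2,t)$, where $t=\dist(q,g_x)$. The difference $\Phi_x-\Phi_x^0$ vanishes at $g_x$, and its Lipschitz constant is at most $\|\nu_x-\nu_x^0\|\le C\|\eta_x-\xi_x\|$. Since $\Phi_x(\hg_x)\le0$, we conclude that
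\begin{equation}\label{eq:Dsmall}
D(x)\le C\|\eta_x-\xi_x\|\qquad\text{whenever }\|\eta_x-\xi_x\|\le c.
\end{equation}

\medskip
{\it Step 3}: Concentration.
Let $E$ be invariant. By \eqref{eq:eta}, the set $E':=\{x\in E:\|\eta_x-\xi_x\|\le L\eps\}$ satisfies
$$m(E')\ge(1-L\eps)^2(1-CL^{-2})\vol(E)\ge\tfrac12m(E)$$
for a suitable $L=L(n,\kappa)$ and small $\eps$. On $E'$ we have $D\le CL\eps$ by \eqref{eq:Dsmall}. The invariance of $\hg$ and $m$ gives $|D\circ s-D|\le C\eps$ for $s\in S$. Now \eqref{eq:exp} follows from Lemma~\ref{le:concentration}, applied to $D-CL\eps$.
\end{proof}

We fix a Borel representative of $D$. Since $\vol\le e^Dm$, the estimate \eqref{eq:exp} implies that $\|e^D-1\|_{L^q(\vol)}\le C_{q,M}\,\eps$ for each fixed $q$ and small $\eps$. Only finitely many values of $q$, depending on $n$, will be used in estimates of this kind.

\begin{lemma}\label{le:equi}
There is $\alpha\ge1-C\eps$ such that
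\begin{equation}\label{eq:equi}
d(\gamma x,\gamma x')\le C_M\,d(x,x')^\alpha\qquad\text{for all $\gamma\in\Gamma$ and $x,x'\in M$.}
\end{equation}
The closure $H$ of the image of $\Gamma$ in the homeomorphism group of $M$ is a compact group which preserves $m$.
\end{lemma}

\begin{proof}
Let $p:=c_1/\eps\ge4n$. For Lipschitz functions $f$ set $N(f):=(\int|df|_{\hg}^p\,dm)^{1/p}$, so that $N(f\circ\gamma)=N(f)$. By H\"older's inequality and \eqref{eq:exp},
$$\|df\|_{L^{p/2}(\vol)}\le\Big(\int e^{(p/2+2)D}dm\Big)^{1/p}N(f)\le C_MN(f),$$
and also $N(f)\le C_M\,\mathrm{Lip}(f)$. We apply Morrey's inequality, whose constant is uniform for exponents $p/2\ge2n$, to the function $d(\gamma x,\cdot)\circ\gamma$. This gives \eqref{eq:equi} with $\alpha=1-2n/p$. The rest follows from the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Good balls on every orbit}

\begin{proposition}\label{pr:good}
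There are $c_2,C_2>0$ such that for every $x\in M$ and $0<r\le1$ there exists $\gamma\in\Gamma$ with
\begin{equation}\label{eq:good}
\int_{B(\gamma x,r)}e^{c_2D/\eps}\,d\vol\le C_2r^n.
\end{equation}
\end{proposition}

\begin{proof}
Set $\lambda:=c_1/(2\eps)$ and $T(x'):=\int_He^{2\lambda D(hx')}\,dh$. The function $T$ is $H$-invariant. By \eqref{eq:exp} and Fubini's theorem, $\int_ET\,dm\le Cm(E)$ for every $H$-invariant Borel set $E$. Hence $T\le C$ almost everywhere.

For fixed $x'$ consider $F(h):=\log\psi_r(d(hx,hx'))$. For $s\in S$ we have $|F(sh)-F(h)|\le(n+1)\eps$. The action of $\Gamma$ on $H$ by left translations is ergodic, because its image is dense. If $F_0$ is a median of $F$, Lemma~\ref{le:concentration} gives $\int_He^{2(F-F_0)}dh\le9$. Since $\int_He^{F-F_0}dh\ge\frac12$, we obtain $\|e^F\|_{L^2(H)}\le6\|e^F\|_{L^1(H)}$. By the Cauchy--Schwarz inequality, for almost every $x'$,
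$$\int_He^{\lambda D(hx')}\psi_r(d(hx,hx'))\,dh\le C\int_H\psi_r(d(hx,hx'))\,dh.$$
We integrate over $x'$ with respect to $m$ and substitute $z=hx'$. This yields
$$\int_H\int_Me^{\lambda D(z)}\psi_r(d(hx,z))\,dm(z)\,dh\le C\int_H\int_M\psi_r(d(hx,z))\,dm(z)\,dh.$$
Both inner integrals are continuous in $h$. Hence there is $\gamma\in\Gamma$ such that $\psi:=\psi_r(d(\gamma x,\cdot))$ satisfies $\int e^{\lambda D}\psi\,dm\le2C\int\psi\,dm$.

Let $I:=\int e^{(\lambda-1)D}\psi\,d\vol$, which is finite. Using $e^{-D}\le w\le e^D$ and $\lambda\ge3$, we get
$$I\le C\int e^D\psi\,d\vol\le CI^{1/2}\Big(\int\psi\,d\vol\Big)^{1/2}.$$
Thus $I\le Cr^n$ by \eqref{eq:weight}. Since $\psi\ge2^{-n-1}$ on $B(\gamma x,r)$, the assertion follows with $c_2=c_1/4$.
\end{proof}

\begin{definition}
A \emph{chart of size $r$ at $x$} is a map $\Psi=\gamma^{-1}\circ\Theta:B_1\to M$, where $\gamma$ satisfies \eqref{eq:good} and $\Theta(y):=\exp_{\gamma x}(ry)$. Here $T_{\gamma x}M$ is identified isometrically with $\R^n$.
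\end{definition}

By \eqref{eq:good}, every chart satisfies
\begin{equation}\label{eq:chartLq}
\|e^{D\circ\Theta}-1\|_{L^q(B_1)}\le C_q\,\eps.
\end{equation}

\subsection{Transition maps}

\begin{lemma}\label{le:transition}
There is $\theta_0(n)\in(0,\frac18]$ such that the following holds if $0<\theta\le\theta_0$ and $\eps+r^2\le c_\theta$. Let $\Psi$ be a chart of size $r$, let $y_0\in B_{1/4}$, and let $\Psi'$ be a chart of size $\theta r$ at $\Psi(y_0)$. Then $\tau:=\Psi^{-1}\circ\Psi'$ is defined on all of $B_1$, and there is $O\in O(n)$ such that
\begin{equation}\label{eq:transition}
\sup_{y\in B_1}|\tau(y)-y_0-\theta Oy|\le C_\theta(\eps+r^2).
\end{equation}
Moreover $y_0+B_{\theta/2}\subset\tau(B_1)\subset y_0+B_{2\theta}$.
\end{lemma}

\begin{proof}
Write $\Psi=\gamma^{-1}\circ\Theta$ and $\Psi'=\gamma'^{-1}\circ\Theta'$. On the open set $\Omega\subset B_1$ where it is defined, $\tau=\Theta^{-1}\circ\gamma\gamma'^{-1}\circ\Theta'$. Set $D_1:=D\circ\Theta\circ\tau$ and $D_2:=D\circ\Theta'$. Since $\gamma\gamma'^{-1}$ preserves $\hg$, the singular values of $\theta^{-1}\nabla\tau$ lie in $[\Lambda^{-1},\Lambda]$, where
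$$\Lambda:=(1+Cr^2)e^{D_1+D_2}.$$
Since it also preserves $m$,
$$\int_\Omega(e^{D_1}-1)^{2q}e^{-D_2}\,dy\le C\theta^{-n}\int_{B_1}(e^{D\circ\Theta}-1)^{2q}e^{D\circ\Theta}\,dy.$$
Together with \eqref{eq:chartLq} for both charts and H\"older's inequality, this gives
\begin{equation}\label{eq:Lambda}
\|\Lambda-1\|_{L^{2n}(\Omega)}\le C_\theta(\eps+r^2).
\end{equation}

The function $f(y):=\min\{r^{-1}d(\gamma\Psi'(y),\Theta(0)),1\}$ is Lipschitz on $B_1$. It equals $|\tau|<1$ on $\Omega$ and $1$ elsewhere. Hence $|\nabla f|\le\theta\Lambda1_\Omega$ and $f(0)<\frac14$. By Morrey's inequality and \eqref{eq:Lambda}, $f\le\frac14+C_n\theta<1$ if $\theta_0$ is small. Thus $\Omega=B_1$.

Now $\tau$ is a bi-Lipschitz embedding, so $\det\nabla\tau$ has constant sign. We apply Theorem~\ref{th:rigidity}(i) to $\theta^{-1}\tau$, composed with a reflection if necessary. Then \eqref{eq:transition} follows from \eqref{eq:Lambda}, Morrey's inequality and $\tau(0)=y_0$. If the right hand side of \eqref{eq:transition} is at most $\theta/8$, the second inclusion is clear, and the first follows by considering the degree on $B_{3/4}$.
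\end{proof}

\section{The invariant equation and almost harmonicity}

\subsection{The equation}

Let $\mathcal H$ be the completion of the Lipschitz functions on $M$ in the norm given by $\int(u^2+|du|^2_{\hg})\,dm$. The group $\Gamma$ acts isometrically on $\mathcal H$. Set
$$p_0:=\frac{4n}{2n+1},\qquad p_1:=\frac{4n}{2n-1},\qquad p_0^*=\frac{4n}{2n-3}>p_1.$$
By H\"older's inequality, $\mathcal H$ embeds into $W^{1,p_0}(M)\subset L^{p_0^*}(M)$, and $L^{p_1}(\vol)$ embeds into $L^2(m)$. In particular, the Poincar\'e inequality holds in $\mathcal H$, and $\mathcal H$ is stable under multiplication by Lipschitz functions.

Let $U\subset M$ be open and $F\in L^\infty(U)$. We say that $Lu=F$ in $U$ if $u$ is locally in $\mathcal H$ and
\begin{equation}\label{eq:L}
\int\langle du,d\zeta\rangle_{\hg}\,dm=\int F\zeta\,dm
\end{equation}
for all Lipschitz functions $\zeta$ with compact support in $U$. This equation is invariant under $\Gamma$. Hence, for a chart $\Psi$ of size $r$ with image in $U$, the function $v:=r^{-1}u\circ\Psi$ solves
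\begin{equation}\label{eq:euclid}
-\Div(a\nabla v)=f\qquad\text{in }B_1.
\end{equation}
Here $a^{ij}(y)$ is the value of $w\sqrt{\det g}\,\hg^{ij}$ at $ry$, in the normal coordinates at $\Theta(0)$. By \eqref{eq:chartLq},
\begin{equation}\label{eq:coeff}
\|a-\Id\|_{L^{8n}}+\|a^{-1}-\Id\|_{L^{8n}}\le C(\eps+r^2),\qquad\|f\|_{L^{2n}}\le Cr\|F\|_\infty.
\end{equation}

In the next two lemmas $a$ is symmetric and positive definite, and solutions are assumed to be local limits of Lipschitz functions in $L^{p_1}$ and in the energy $\int a\nabla v\cdot\nabla v$. Suprema are essential suprema.

\subsection{Harmonic approximation}

The first lemma is the local boundedness estimate for non-uniformly elliptic equations, see Trudinger \cite{Tr}. We recall the argument to fix the exponents.

\begin{lemma}\label{le:moser}
Let $\|a\|_{L^{2n}(B_1)}+\|a^{-1}\|_{L^{2n}(B_1)}\le K$ and $0<t<t'\le1$. If $-\Div(a\nabla z)=f+\Div V$ in $B_{t'}$, then
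$$\sup_{B_t}|z|\le C_{K,t,t'}\big(\|z\|_{L^{p_1}(B_{t'})}+\|f\|_{L^{2n}(B_{t'})}+\|a^{-1/2}V\|_{L^{4n}(B_{t'})}\big).$$
\end{lemma}

\begin{proof}
Let $k>0$ be larger than the sum of the last two norms, and set $\bar z:=z^++k$. For $\beta\ge1$ we test with $\zeta^2(\bar z^{2\beta-1}-k^{2\beta-1})$, continuing the power linearly above a high level. This gives
$$\int\zeta^2a\nabla\bar z^\beta\cdot\nabla\bar z^\beta\le C\beta^2\int\big(|a||\nabla\zeta|^2+\zeta^2b\big)\bar z^{2\beta},$$
where $b:=|f|/k+|a^{-1/2}V|^2/k^2$ satisfies $\|b\|_{L^{2n}}\le2$. By the inequalities of H\"older and Sobolev,
$$\|\zeta\bar z^\beta\|_{L^{p_0^*}}\le C_K\beta\|\zeta\|_{W^{1,\infty}}\|\bar z^\beta\|_{L^{p_1}(\operatorname{supp}\zeta)}.$$
Since $p_0^*>p_1$, Moser's iteration bounds $\sup\bar z$. The same applies to $-z$.
\end{proof}

As in \cite{FJM,CDM}, we now split a solution into a harmonic part and a remainder which is linear in the deficit.

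\begin{lemma}\label{le:onestep}
Let $\sigma:=\|a-\Id\|_{L^{8n}}+\|a^{-1}-\Id\|_{L^{8n}}\le1$ and let $v$ solve \eqref{eq:euclid}. Suppose that $|v-\ell|\le E$ in $B_1$, where $\ell$ is affine with gradient $b$. Set $N:=\sigma(|b|+E)+\|f\|_{L^{2n}}$. Then there is an affine function $\ell'$ such that
$$|\nabla\ell'-b|\le C_n(E+N),\qquad\sup_{B_t}|v-\ell'|\le C_n(t^2E+N)\quad\text{for }0<t\le\tfrac12.$$
\end{lemma}

\begin{proof}
Note that $\|a^{-1/2}(a-\Id)\|_{L^{4n}}\le C_n\sigma$. The function $z:=v-\ell$ solves $-\Div(a\nabla z)=f+\Div((a-\Id)b)$. By Caccioppoli's inequality, $\|a^{1/2}\nabla z\|_{L^2(B_{7/8})}\le C_n(E+N)$. We rewrite the equation as
$$-\Delta z=f+\Div V,\qquad V:=(a-\Id)(b+\nabla z).$$
H\"older's inequality gives $\|V\|_{L^{p_0}(B_{7/8})}\le C_nN$. Let $z_1\in W_0^{1,p_0}(B_{7/8})$ be the solution of $-\Delta z_1=f+\Div V$. By the Calder\'on--Zygmund estimate and the Sobolev embedding, $\|z_1\|_{L^{p_1}}\le C_nN$.

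The difference $h:=z-z_1$ is harmonic, so that $\|h\|_{C^2(B_{3/4})}\le C_n(E+N)$. In $B_{3/4}$ we have
$$-\Div(a\nabla z_1)=f+\Div\big((a-\Id)(b+\nabla h)\big).$$
Lemma~\ref{le:moser} therefore gives $\sup_{B_{1/2}}|z_1|\le C_nN$. The assertion follows with $\ell'(y):=\ell(y)+h(0)+\nabla h(0)\cdot y$.
\end{proof}

\section{Nondegeneracy at all scales}\label{se:iteration}

Fix $x\in M$ and a small $r_0>0$. Let $\theta=\theta(n)\le\theta_0$ be a number to be chosen in the next proof. For $k\ge0$ we choose a chart $\Psi_k=\gamma_k^{-1}\circ\Theta_k$ of size $r_k$ at $x$, where
$$r_k:=\theta^kr_0,\qquad\sigma_k:=\eps+r_k^2,\qquad U_k:=\Psi_k(B_1).$$
We assume that $\sigma_0$ is small in terms of $n$ and $\kappa$. By Lemmas~\ref{le:transition} and~\ref{le:equi}, the sets $U_k$ decrease to $\{x\}$, and
\begin{equation}\label{eq:annulus}
x'\in U_k\setminus U_{k+1}\quad\Longrightarrow\quad\theta/2\le|\Psi_k^{-1}(x')|<1.
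\end{equation}
For such $x'$ we have $\theta r_k/2\le d(\gamma_kx,\gamma_kx')\le r_k$. Thus, by \eqref{eq:equi},
\begin{equation}\label{eq:scales}
d(x,x')\le C_Mr_k^\alpha,\qquad r_k\le C_Md(x,x')^\alpha.
\end{equation}

Let $u$ be a bounded solution of $Lu=F$ in $U_0$. Set $v_k:=r_k^{-1}u\circ\Psi_k$, and let $\ell_k$ be the $L^2(B_1)$ projection of $v_k$ onto the affine functions. We define
$$b_k(u):=\nabla\ell_k,\qquad E_k(u):=\sup_{B_1}|v_k-\ell_k|.$$
Note that $b_k$ is linear in $u$.

\begin{lemma}\label{le:recursion}
There are $\theta(n)$ and $A,C_1\ge1$ such that $Y_k:=E_k+Ar_k\|F\|_\infty$ satisfies
\begin{equation}\label{eq:recursion}
Y_{k+1}\le\tfrac14Y_k+C_1\sigma_k|b_k|,\qquad\big||b_{k+1}|-|b_k|\big|\le C_1(Y_k+\sigma_k|b_k|).
\end{equation}
\end{lemma}

\begin{proof}
We have $v_{k+1}=\theta^{-1}v_k\circ\tau$, where $\tau$ is as in Lemma~\ref{le:transition} with $y_0=0$. We apply Lemma~\ref{le:onestep} to $v_k$ with $t=2\theta$. With \eqref{eq:coeff} and \eqref{eq:transition} we get
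$$\sup_{y\in B_1}|v_{k+1}(y)-\theta^{-1}\ell'(\theta Oy)|\le C_n\theta E_k+C_\theta N_k,$$
where $N_k:=\sigma_k(|b_k|+E_k)+r_k\|F\|_\infty$ and $|\nabla\ell'-b_k|\le C(E_k+N_k)$. The projection onto affine functions is bounded in $L^\infty(B_1)$. Hence
$$E_{k+1}\le C_n'\theta E_k+C_\theta N_k,\qquad|b_{k+1}-O^Tb_k|\le C_\theta(E_k+N_k).$$
We fix $\theta\le\theta_0$ with $C_n'\theta\le\frac18$. For small $\sigma_0$ it follows that $E_{k+1}\le\frac14E_k+C\sigma_k|b_k|+Cr_k\|F\|_\infty$. Since $r_{k+1}\le r_k/8$, we obtain \eqref{eq:recursion} for $A$ large.
\end{proof}

We now fix $\delta:=\min\{\theta/8,1/(8C_1)\}$ and require that $\sigma_0\le\delta/(8C_1)$.

\begin{lemma}\label{le:growth}
The following assertions hold.
\begin{enumerate}
\item[(i)] $\osc_{U_k}u\le Cr_ke^{C\eps k}(|b_0|+Y_0)$.
\item[(ii)] Let $\delta'\in[\delta/2,\delta]$. If $b_j\ne0$ and $Y_j\le\delta'|b_j|$, then for all $k\ge j$
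$$Y_k\le\delta'|b_k|\qquad\text{and}\qquad|b_k|\ge c\,e^{-C\eps(k-j)}|b_j|.$$
\item[(iii)] If $Y_k\ge\delta|b_k|$, then $Y_{k+1}\le\frac12Y_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:recursion}, $Z_k:=|b_k|+2C_1Y_k$ satisfies $Z_{k+1}\le(1+C\sigma_k)Z_k$. This gives (i). For (ii) let $t_k:=Y_k/|b_k|$. As long as $t_k\le\delta'$, we have
$$\frac{|b_{k+1}|}{|b_k|}\ge1-C_1(t_k+\sigma_k)\ge\frac34,\qquad t_{k+1}\le\frac12t_k+2C_1\sigma_k\le\delta'.$$
Summing the second inequality gives $\sum_{i=j}^k(t_i+\sigma_i)\le C(1+\eps(k-j))$. The lower bound for $|b_k|$ then follows from the first. Assertion (iii) is immediate from \eqref{eq:recursion}.
\end{proof}

Every solution of $Lu=F$ is locally bounded, by Lemma~\ref{le:moser} in ordinary coordinates. By (i), applied at each point, it has a continuous representative. We use this representative from now on.

\begin{proposition}\label{pr:separation}
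Let $u$ be a bounded solution of $Lu=F$ in $U_0$ with values in an $n$-dimensional Euclidean space. Assume that for some $c_*>0$ and all unit vectors $\xi$,
\begin{equation}\label{eq:cone}
|b_0(\xi\cdot u)|\ge c_*,\qquad Y_0(\xi\cdot u)\le\delta|b_0(\xi\cdot u)|.
\end{equation}
Then $|u(x')-u(x)|\ge c\,c_*r_ke^{-C\eps k}$ for all $x'\in U_k\setminus U_{k+1}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:growth}(ii), the linear map $\xi\mapsto b_k(\xi\cdot u)\in\R^n$ is injective, hence bijective. Let $y:=\Psi_k^{-1}(x')$, and choose a unit vector $\xi$ such that $b_k=b_k(\xi\cdot u)$ is a positive multiple of $y$. By \eqref{eq:annulus} and the choice of $\delta$,
$$r_k^{-1}\xi\cdot(u(x')-u(x))\ge|b_k||y|-2Y_k\ge\tfrac14\theta|b_k|\ge c\,c_*e^{-C\eps k}.\qedhere$$
\end{proof}

\section{Proof of the main results}

\subsection{Conjugacy to isometries of the given metric}

\begin{proof}[Proof of Theorem~\ref{th:main}]
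In this proof all constants may depend on $M$. The group $G:=\Isom(M)$ is a compact Lie group. By the equivariant embedding theorem \cite{Mo}, we may regard $G$ as a closed subgroup of some $O(N)$ and find a smooth embedding $\imath:M\to\R^N$ with $\imath(Rx)=R\,\imath(x)$ for $R\in G$. We may assume that $\int\imath\,d\vol=0$ and that $\imath(M)$ spans $\R^N$. Then the matrix distance on $G$ is comparable to the uniform distance on $M$.

\medskip
{\it Step 1}: The isometric action.\\
Each $\gamma\in\Gamma$ preserves $\hg$, so that $\dist(d\gamma,O(M))\le C(e^{D+D\circ\gamma}-1)$. Since $\gamma$ preserves $m$, the estimate \eqref{eq:exp} and H\"older's inequality bound the $L^{2n}(\vol)$ norm of this function by $C\eps$, uniformly in $\gamma$. By Lemma~\ref{le:global} and density, every $h\in H$ is within uniform distance $C\eps$ of an isometry.

Let $R(h)$ be the first element of a fixed dense sequence in $G$ whose uniform distance from $h$ is less than $2C\eps$. Then $R$ is Borel and $|R(hk)-R(h)R(k)|\le C\eps$. Lemma~\ref{le:hom} provides a Borel homomorphism $\rho:H\to G$ with
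\begin{equation}\label{eq:rho}
d(hx,\rho(h)x)\le C\eps\qquad\text{for all $h\in H$, $x\in M$.}
\end{equation}

\medskip
{\it Step 2}: An equivariant solution.\\
The map $F_0:=-\Delta_g\imath$ is smooth, $G$-equivariant and has mean zero. Set
$$\tilde F(x):=\int_H\rho(h)^{-1}F_0(hx)\,dh,\qquad F:=\tilde F-\frac1{m(M)}\int_M\tilde F\,dm.$$
Then $F\circ\gamma=\rho(\gamma)F$. Moreover $\|F-F_0\|_\infty\le C\eps$, by \eqref{eq:rho} and because $\|w-1\|_{L^1}\le C\eps$. Let $u\in\mathcal H^N$ be the unique solution of
$$Lu=F\quad\text{in }M,\qquad\int_Mu\,dm=0.$$
Since $u\circ\gamma$ and $\rho(\gamma)u$ solve the same problem,
\begin{equation}\label{eq:equivariant}
u\circ\gamma=\rho(\gamma)u\qquad\text{for all }\gamma\in\Gamma.
\end{equation}

The difference $z:=u-\imath$ satisfies
$$\int\langle dz,d\zeta\rangle_{\hg}\,dm=\int(wF-F_0)\zeta\,d\vol+\int\big(\langle d\imath,d\zeta\rangle_g-w\langle d\imath,d\zeta\rangle_{\hg}\big)\,d\vol.$$
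The data on the right hand side are of order $\eps$ in $L^q$ for each fixed $q$, and $|\int z\,dm|\le C\eps$. Testing with $z$ and using the Poincar\'e inequality, we get $\|z\|_{L^{p_1}}\le C\eps$. Lemma~\ref{le:moser}, applied in a fixed finite family of coordinate balls, now yields
\begin{equation}\label{eq:uiota}
\sup_M|u-\imath|\le C\eps.
\end{equation}

Let $\Pi$ be the nearest point projection onto $\imath(M)$, which commutes with $G$. We define
$$\phi:=\imath^{-1}\circ\Pi\circ u.$$
This map is continuous. By \eqref{eq:equivariant} and \eqref{eq:uiota} it satisfies $\phi\circ\gamma=\rho(\gamma)\circ\phi$ and \eqref{eq:close}.

\medskip
{\it Step 3}: Nondegeneracy at the first scale.\\
Fix $x\in M$ and choose charts $\Psi_k$ at $x$ as in Section~\ref{se:iteration}. Let $T\subset\R^N$ be the tangent space of $\imath(M)$ at $\imath(\phi(x))$, and let $P_T$ be the orthogonal projection onto $T$. For a unit vector $\xi\in T$ set $\xi':=\rho(\gamma_0)\xi$. By \eqref{eq:equivariant} and \eqref{eq:uiota},
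$$r_0^{-1}\xi\cdot u\circ\Psi_0=r_0^{-1}\xi'\cdot u\circ\Theta_0=r_0^{-1}\xi'\cdot\imath\circ\Theta_0+O(\eps/r_0).$$
The vector $\xi'$ is tangent to $\imath(M)$ at $\imath(\phi(\gamma_0x))$, and $\phi(\gamma_0x)$ is $C\eps$-close to $\Theta_0(0)=\gamma_0x$. Since $\imath$ is a smooth embedding, it follows that
$$|b_0(\xi\cdot u)|\ge c-C(r_0+\eps/r_0),\qquad Y_0(\xi\cdot u)\le C(r_0+\eps/r_0).$$
We first fix $r_0$ and then $\eps_0$, both independently of $x$, such that $P_Tu$ satisfies \eqref{eq:cone} with $c_*=c/2$.

\medskip
{\it Step 4}: The H\"older bounds and conclusion.\\
Let $x'\in U_k\setminus U_{k+1}$. Since $r_0$ is fixed, $e^{C\eps k}\le Cr_k^{-C\eps}$. Lemma~\ref{le:growth}(i), applied to the components of $u$, and \eqref{eq:scales} give
$$d(\phi(x),\phi(x'))\le C|u(x)-u(x')|\le Cr_k^{1-C\eps}\le Cd(x,x')^{1-C\eps}.$$
The vector $u-\imath\circ\phi$ is bounded and normal to $\imath(M)$ at $\imath\circ\phi$. Hence $|P_T(u(x')-u(x))|\le Cd(\phi(x),\phi(x'))$. By Proposition~\ref{pr:separation} and \eqref{eq:scales},
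$$d(\phi(x),\phi(x'))\ge c\,r_k^{1+C\eps}\ge c\,d(x,x')^{1+C\eps}.$$

If $x'\notin U_0$, then $d(\gamma_0x,\gamma_0x')\ge r_0$. Thus $d(x,x')\ge c$ by \eqref{eq:equi}. Moreover, by \eqref{eq:close},
$$d(\phi(x),\phi(x'))=d(\phi(\gamma_0x),\phi(\gamma_0x'))\ge r_0-C\eps\ge r_0/2.$$
So \eqref{eq:holder} holds in all cases. In particular $\phi$ is injective. By invariance of domain its image is open, and it is also closed. Hence $\phi$ is a homeomorphism.
\end{proof}

\subsection{An invariant smooth structure}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
We call $v$ harmonic if $Lv=0$. For such functions $Y_k=E_k$ is a seminorm. All smallness conditions on $\eps$ below depend only on $n$ and $\kappa$.

\medskip
{\it Step 1}: Harmonic coordinates.\\
Let $\Psi$ be a chart of size $r\le\sqrt\eps$ at an arbitrary point. By minimizing the energy we find a harmonic map $X:\Psi(B_1)\to\R^n$ such that $z(y):=r^{-1}X(\Psi(y))-y$ has zero boundary values. It solves $-\Div(a\nabla z^i)=\Div((a-\Id)e_i)$. The energy estimate, \eqref{eq:coeff} and Lemma~\ref{le:moser} give $|z|\le C\eps$ in $B_{1/2}$.

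Set $U:=\Psi(B_{\theta/4})$. For each $x\in U$ we choose charts $\Psi_k$ at $x$ with $r_0=\theta r$. By Lemma~\ref{le:transition} we have $U\subset U_0\subset\Psi(B_{1/2})$, and for unit vectors $\xi$,
$$|b_0(\xi\cdot X)|\ge\tfrac12,\qquad Y_0(\xi\cdot X)\le C\eps\le\tfrac12\delta|b_0(\xi\cdot X)|.$$
Lemma~\ref{le:growth}(ii) and Proposition~\ref{pr:separation} show that, for all $\xi\in\R^n$, $k\ge0$ and $x'\in U_k\setminus U_{k+1}$,
\begin{gather}
Y_k(\xi\cdot X)\le\tfrac12\delta|b_k(\xi\cdot X)|,\qquad|b_k(\xi\cdot X)|\ge ce^{-C\eps k}|\xi|,\label{eq:X1}\\
|X(x')-X(x)|\ge cr_ke^{-C\eps k}.\label{eq:X2}
\end{gather}
Thus $X$ is injective on $U$, and so is a homeomorphism of $U$ onto an open set.

\medskip
{\it Step 2}: Harmonic functions are $C^1$ functions of $X$.\\
Let $v$ be harmonic in an open set $V\subset U$ and let $V'\subset V$ be compact. By \eqref{eq:equi} there is $j$ such that the sets $U_j$, for all $x\in V'$, lie in one compact subset of $V$. We write $C'$ for constants which are independent of $x\in V'$ and of $k\ge j$.

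By \eqref{eq:X1} there is a unique $\xi_k\in\R^n$ such that $z_k:=v-\xi_k\cdot X$ satisfies $b_k(z_k)=0$. Then Lemma~\ref{le:growth}(ii) forces
$$Y_i(z_k)\ge\delta|b_i(z_k)|\qquad\text{for }j\le i\le k.$$
For $i=j$, this and \eqref{eq:X1} give $\frac12|b_j(\xi_k\cdot X)|\le|b_j(v)|+Y_j(v)/\delta$. Hence $|\xi_k|\le C'$ and $Y_j(z_k)\le C'$. By Lemma~\ref{le:growth}(iii) we get $Y_k(z_k)\le C'2^{-k}$. Next, by \eqref{eq:recursion},
$$|b_{k+1}((\xi_{k+1}-\xi_k)\cdot X)|=|b_{k+1}(z_k)|\le C'2^{-k}.$$
For small $\eps$, \eqref{eq:X1} now gives $|\xi_{k+1}-\xi_k|\le C'(2/3)^k$. Let $\xi(x)$ be the limit of $\xi_k$.

For $x'\in U_k\setminus U_{k+1}$ we have $|z_k(x')-z_k(x)|\le2r_kY_k(z_k)$. With \eqref{eq:X2} we obtain
$$|v(x')-v(x)-\xi(x)\cdot(X(x')-X(x))|\le C'(2/3)^k|X(x')-X(x)|.$$
By \eqref{eq:X2}, $k\to\infty$ uniformly as $|X(x')-X(x)|\to0$. Therefore $v\circ X^{-1}$ is uniformly differentiable on compact sets, and so it is of class $C^1$.

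\medskip
{\it Step 3}: Conclusion.\\
By Step 2, the maps $X$ form a $C^1$ atlas of $M$. Elements of $\Gamma$ preserve harmonic functions. By Caccioppoli's inequality, locally uniform limits of harmonic functions are harmonic, so all elements of $H$ preserve them as well. Hence, again by Step 2, each $h\in H$ is a $C^1$ diffeomorphism for this atlas.

A compact group which acts continuously and effectively by $C^1$ diffeomorphisms on a connected $C^1$ manifold is a Lie group, and the action is of class $C^1$ \cite[Chapter V]{MZ}. A $C^1$ action of a compact Lie group on a compact manifold is $C^1$ equivalent to a smooth action \cite{Pa70}. Averaging a smooth metric over $H$ completes the proof.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{co:C1}]
Let $\rho$ and $\phi$ be as in Theorem~\ref{th:main}. By \eqref{eq:rho}, $|\rho(s)-\rho_0(s)|\le C\eps$ for $s\in S$. Property (T) implies that $H^1(\Gamma,\mathrm{Ad}\circ\rho_0)=0$, see \cite{BHV}. By Weil's theorem \cite{We}, the conjugacy class of $\rho_0$ is therefore a neighbourhood of $\rho_0$ in $\mathrm{Hom}(\Gamma,G)\subset G^S$. This class is a compact homogeneous submanifold of $G^S$. Hence $\rho=R^{-1}\rho_0R$ for some $R\in G$ with $|R-\Id|\le C\eps$, and $R\circ\phi$ is the required conjugacy.
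\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:uniform}]
The homeomorphism group of $M$ is separable and metrizable, so the given group has a countable dense subgroup $\Gamma$. We apply Theorems~\ref{th:main} and~\ref{th:smooth} with the Kazhdan pair $(\Gamma,1)$. The conclusions extend to the closure of $\Gamma$, since a uniform limit of isometries is an isometry.
\end{proof}

\end{document}
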